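# Tezuka's conjecture fails for $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tezuka conjectured that a finite Chevalley group and the free loop space of the corresponding classifying space have isomorphic mod $\ell$ cohomology rings when $q\equiv1\pmod\ell$, or $q\equiv1\pmod4$ for $\ell=2$. We disprove this for $E_8(q)$ at $\ell=3$, for every $q\equiv4,7\pmod9$. We also determine, under the same congruence condition, exactly which simply connected Chevalley groups have a fundamental class in the sense of Grodal and Lahtinen. Among all connected groups, even the Betti numbers can differ, for every such $\ell$ and $q$.

## 1. Introduction

Let $G$ be a split connected reductive group over $\mathbb Z$, of rank $r$ and dimension $d$, and let $K\subset G(\mathbb C)$ be a maximal compact subgroup. Throughout, $\ell$ is a prime, cohomology has coefficients in $\mathbb F_\ell$, and $q$ is a prime power with
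$$q\equiv1\pmod\ell,\qquad\text{and}\quad q\equiv1\pmod4\ \text{ if }\ell=2.$$
Write $\ell^k$ for the $\ell$-part of $q-1$, and $G(q)=G(\mathbb F_q)$.

**Conjecture (Tezuka [Te]; see [Ka1, Ka2, GL]).** The graded rings $H^*(G(q))$ and $H^*(\mathcal LBK)$ are isomorphic, where $\mathcal L$ denotes the free loop space.

Tezuka's note assumes that $G$ is simply connected. The later formulations allow any connected $G$.

### Previous results

The conjecture holds for $GL_n$ [Q2], for large $\ell$, and in a number of cases where $H^*(BK)$ is polynomial (see [KK, Ka2, GL]). Kameko obtained isomorphisms of graded vector spaces when $q$ is a sufficiently divisible power of the characteristic [Ka1], and for spin groups at $\ell=2$ [Ka2].

The strongest general results are due to Grodal and Lahtinen [GL, §1]. After $\ell$-completion there is a fibration $K\to BG(q)\to BK$. They say that $G(q)$ has a *fundamental class* if $H_d(K)\to H_d(G(q))$ is nonzero. For semisimple $G$ they prove the following.

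* A fundamental class exists if and only if $H^*(G(q))$ is free of rank one over $H^{*+d}(\mathcal LBK)$ with its string product. The two cohomologies are then isomorphic as graded vector spaces, and as rings up to filtration.
* A fundamental class exists if $k$ is sufficiently large.
* For $G$ simple and simply connected, it exists except possibly when $(G,\ell)$ is one of
$$(E_8,5),\quad(F_4,3),\ (E_6,3),\ (E_7,3),\ (E_8,3),\quad(E_6,2),\ (E_7,2),\ (E_8,2).\tag{1}$$

They report no example without a fundamental class, and ask whether one always exists.

### New results

**Theorem A.** If $q\equiv4$ or $7\pmod9$, then $H^*(E_8(q);\mathbb F_3)$ and $H^*(\mathcal LBE_8;\mathbb F_3)$ are not isomorphic as graded rings.

Thus the conjecture fails in its original form, for example for $E_8(4)$. The next theorem decides all eight cases in (1).

**Theorem B.** Let $G$ be simple and simply connected. Then $G(q)$ has no fundamental class if $G=E_8$, $\ell=3$ and $q\equiv4,7\pmod9$. In every other case it has one.

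**Theorem C.** For every $\ell$ and $q$ as above, there are a connected reductive $G$ and an integer $i$ with $\dim H^i(G(q))\ne\dim H^i(\mathcal LBK)$.

We do not decide whether the Betti numbers differ in Theorem A, or whether the rings agree in the positive cases of Theorem B.

### Method

We share a starting point with the work of Levi and Seeliger [LS] on $G_2(q)$ and $\mathrm{Sol}(q)$. They use the Quillen–Friedlander fibre square, in which the Frobenius twist is invisible on mod $\ell$ homology, and recover the finer structure from Pontryagin products and Bocksteins. We apply the square to the maximal torus, equivariantly for subgroups of the Weyl group. The obstruction for $E_8$ is a Pontryagin cube, which we identify with a nonzero Bockstein.

## 2. The fibre square and top components

Let $T\subset K$ be a maximal torus, with normalizer $N$, Weyl group $W$ and lattice $L=\pi_1T$. Write $T(q)\subset N(q)\subset G(q)$ for the rational points of the split torus and of its normalizer.

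By [Fr, Theorem 12.2] and [FM, Theorem 1.4], the $\ell$-completion of $BG(q)$ is the homotopy pullback $Y$ of
$$BK^\wedge_\ell\xrightarrow{(1,\psi^q)}BK^\wedge_\ell\times BK^\wedge_\ell\xleftarrow{\ \mathrm{diag}\ }BK^\wedge_\ell ,$$
where $\psi^q$ is induced by Frobenius.

Let $\widetilde Q$ be an $\ell$-subgroup of the Tits group $\widetilde W\subset N$, and put $S=T\widetilde Q$. Frobenius is the $q$-th power map on the torus and fixes the Tits group. So, by naturality, $\psi^q$ is induced on $BS$ by $\psi(tn)=t^qn$. The pullback of $Y$ to $BS$ is therefore mod $\ell$ equivalent to the Borel construction of the $S$-manifold
$$K_\psi=K,\qquad s\cdot g=sg\psi(s)^{-1}.\tag{2}$$
The submanifold $T\subset K_\psi$ is an orbit. The map $T_{hT}=BT[q-1]\to Y$ corresponds to the inclusion $T(q)\subset G(q)$.

**From here to the end of Section 5, $\ell$ is odd and $G$ is simply connected of type $F_4$, $E_6$, $E_7$ or $E_8$.**

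Let $A\cong L/\ell^kL$ be the Sylow $\ell$-subgroup of $T(q)$. Identify $V=L/\ell L$ with the $\ell$-torsion of $A$ and of $T$. No root vanishes on $V$, and $W$ acts faithfully on $V$ by Minkowski's lemma. Hence the centralizer of $V$ is the torus, and the normalizer of $V$ is that of the torus.

Every $\ell$-subgroup $Q\le W$ lifts to the Tits group, giving $A\rtimes Q\le G(q)$. By the order formula for $G(q)$, this is a Sylow subgroup when $Q$ is one.

There is a $W$-equivariant identification
$$H^*(A)=\Lambda(x_1,\dots,x_r)\otimes\operatorname{Sym}V^*,$$
with $|x_i|=1$ and with $V^*\subset\operatorname{Sym}V^*$ in degree $2$. For a cohomology class $y$ of a group containing $A$, let $\operatorname{top}(y)\in\operatorname{Sym}V^*$ be the coefficient of $x_1\cdots x_r$ in $y|_A$. Let $\Delta$ be the product of the positive roots, and $\Delta_\Psi$ the corresponding product for a subsystem $\Psi$.

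**Lemma 2.1.** The only elementary abelian $\ell$-subgroup of $N$ or $N(q)$ of rank at least $r$ is $V$.

*Proof.* It suffices to show that $\operatorname{codim}V^B>j$ for every elementary abelian $B\le W$ of rank $j\ge1$.

The $B$-module $L\otimes\mathbb Q$ has $n\ge j$ nontrivial simple summands, each of dimension $\ell-1$. A lattice in such a summand has a one-dimensional fixed space mod $\ell$. Filtering $L$ gives $\operatorname{codim}V^B\ge(\ell-2)n$.

This leaves the case $\ell=3$, $n=j$. Then $B$ is generated by rotations of order $3$ in $j$ orthogonal planes. Each rotation lies in a parabolic subgroup of rank two, necessarily of type $A_2$, with simple roots $\alpha_i,\beta_i$. The two coroots are part of a basis of $L$, so the rotation fixes $v\in V$ exactly when $\alpha_i(v)=\beta_i(v)=0$.

Thus $V^B$ is the kernel of $(\alpha_i,\beta_i)_i\colon V\to\mathbb F_3^{2j}$. The images of the $\alpha_i^\vee$ span the $j$-dimensional subspace on which $\alpha_i=\beta_i$ for all $i$. A simple coroot adjacent to the first $A_2$ in the Dynkin diagram maps outside this subspace. ∎

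**Lemma 2.2.** For $y\in H^*(A\rtimes Q)$,
$$\big(\operatorname{tr}^{G(q)}_{A\rtimes Q}y\big)\big|_A=[T(q):A]\sum_{w\in W/Q}w(y|_A).$$

*Proof.* Apply the double coset formula. The transfer to $A$ from a subgroup $A'$ not containing $V$ is zero, because it factors through the transfer to $A'\times\mathbb Z/\ell$. By Lemma 2.1, the remaining double cosets are those in $N(q)$. ∎

**Lemma 2.3.** For $y\in H^d(G(q))$ we have $\operatorname{top}(y)=\langle y,[K]\rangle\Delta$, up to a nonzero scalar. In particular, a fundamental class exists if and only if some class of degree $d$ has nonzero top component.

*Proof.* Pull $y$ back to $H^d_V(K_\psi)$. The group $V$ acts by ordinary conjugation. Its fixed set is $T$, with normal bundle $T\times\mathfrak k/\mathfrak t$ and equivariant Euler class $\pm\Delta$. The localization formula [AP, §5.3] gives
$$\int_Ty=\pm\Delta\int_Ky\quad\text{in }H^*(V).$$
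The map $BV\times T=B(V\times L)\to BT[q-1]$ is induced by the inclusion of $V$ and the reduction of $L$. It preserves the polynomial generators, and sends the $x_i$ to a basis of $H^1(T)$ modulo $H^1(V)$. So $\int_Ty$ is $\operatorname{top}(y)$ up to a nonzero scalar. ∎

## 3. A ring isomorphism forces a fundamental class

For a homogeneous element $x$ of a graded-commutative ring $R$, let $\kappa(x)$ be the Krull dimension of $R/\operatorname{ann}(x)$, with $\kappa(0)=-\infty$.

**Lemma 3.1.** Let $x$ lie in $H^*(BK)$, respectively $H^*(G(q))$. Then $\kappa(x)\le r$, with equality if and only if $x$ has nonzero restriction to $BT$, respectively $A$.

*Proof.* By Quillen [Q1], minimal primes correspond to conjugacy classes of maximal elementary abelian $\ell$-subgroups, and the dimension of the prime is the rank of the subgroup. Such subgroups are conjugate into $N$ by [BS], respectively into $N(q)$ by Sylow's theorem. By Lemma 2.1, the ring has dimension $r$ and has exactly one prime $\mathfrak p$ of that dimension. It consists of the classes with nilpotent restriction to $BT$, respectively $A$.

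Zero divisors in $H^*(BT)$ and $H^*(A)$ are nilpotent. So if $x$ has nonzero restriction, then $\operatorname{ann}(x)\subset\mathfrak p$ and $\kappa(x)=r$.

If $x$ restricts to zero, then $x\cdot\operatorname{tr}(f)=0$ for every $f\in\operatorname{Sym}V^*$. Here $\operatorname{tr}$ is the Becker–Gottlieb transfer from $BT$, respectively the transfer from $A$. The class $\operatorname{tr}(f)$ restricts to a nonzero scalar multiple of $\sum_Wwf$, by [BM] or Lemma 2.2. This sum is nonzero for some $f$, by Dedekind's independence of automorphisms. Hence $\operatorname{ann}(x)\not\subset\mathfrak p$ and $\kappa(x)<r$. ∎

**Proposition 3.2.** If $H^*(\mathcal LBK)\cong H^*(G(q))$ as graded rings, then $G(q)$ has a fundamental class.

*Proof.* We have $H^*(\mathcal LBK)=H_K^*(K)$ for the conjugation action. Let $i\colon\{1\}\to K$ be the inclusion, and put $\omega=i_!(1)$, of degree $d$. The Gysin map $i_!$ is injective, being split by integration over $K$. Also $i^*$ is onto, and $x\omega=i_!(i^*x)$. Therefore $\kappa(x\omega)=\kappa(i^*x)$, the right side being computed in $H^*(BK)$. Lemma 3.1 gives
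$$\kappa(\omega)=r,\qquad\kappa(x\omega)<r\ \text{ for every $x$ of odd degree}.$$

An isomorphism carries $\omega$ to a class $y\in H^d(G(q))$ with the same properties. By Lemma 3.1, $y|_A$ is nonzero and is annihilated by the restriction of every class of odd degree. By Lemma 2.2 it is thus annihilated by
$$\sum_{w\in W}w(f)\,w(x_i)\qquad(f\in\operatorname{Sym}V^*,\ 1\le i\le r).$$
By Dedekind's lemma, each $x_i$ is a linear combination of these elements over the fraction field of $\operatorname{Sym}V^*$. So $x_i\cdot y|_A=0$ for all $i$, which means that $y|_A=\operatorname{top}(y)\,x_1\cdots x_r$. Hence $\operatorname{top}(y)\ne0$, and Lemma 2.3 applies. ∎

## 4. The obstruction for $E_8$

### 4.1 A Pontryagin cube

The next proposition concerns an arbitrary lattice. It was suggested by a class relating $\Lambda^p$ to the Frobenius twist, studied by Petrov [Pe]. The proof does not use that work.

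**Proposition 4.1.** Let a finite group $P$ act on a lattice $L$ of rank $r$, and put $V=L/3L$. Suppose that some $\omega\in H^r(V\rtimes P;\mathbb F_3)$ has nonzero pullback to $H^r(L;\mathbb F_3)$. Then, for every $c\in H^1(P;V)$, the product $c^3\in H^3(P;\Lambda^3V)$ is zero.

*Proof.* For an abelian group $M$, let $\mathcal B(M)$ be the normalized chain complex of the simplicial set $BM$ over $\mathbb F_3$, with its Pontryagin product. If $P$ acts on $M$, filter $\operatorname{Hom}_P(C_*(EP),\mathcal B(M))$ by degree in $EP$. This gives a spectral sequence with
$$E_2^{s,t}(M)=H^s(P;H_t(M)),\qquad d_2\colon E_2^{s,t}\to E_2^{s+2,t+1}.$$
From $E_2$ onwards it is natural for morphisms in the derived category $D(\mathbb F_3P)$. Note that $H_t(L)=\Lambda^tV$.

*Step 1: the map $\iota\colon\mathcal B(L)\to\mathcal B(V)$ has a left inverse in $D(\mathbb F_3P)$.*

Regard $\omega$ as a morphism $\mathcal B(V)\to\mathbb F_3[r]$. The pairing
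$$\mathcal B(V)\otimes\mathcal B(L)\longrightarrow\mathcal B(V)\xrightarrow{\ \omega\ }\mathbb F_3[r]$$
gives a morphism $\mathcal B(V)\to\mathcal B(L)^\vee[r]$. Its composite with $\iota$ is given on homology by the perfect pairings $\Lambda^tV\otimes\Lambda^{r-t}V\to\Lambda^rV\cong\mathbb F_3$. So this composite is an isomorphism.

*Step 2: $\iota_*(c^3)\in E_2^{3,3}(V)$ is in the image of $d_2$.*

Represent $c$ by a homogeneous cocycle. It defines an equivariant simplicial map
$$EP\to BV,\qquad(g_0,\dots,g_n)\mapsto[\,c(g_0,g_1)\,|\cdots|\,c(g_{n-1},g_n)\,].$$
Let $\sigma_c$ be the induced chain map, a cocycle of total degree zero. The Hom complex is an algebra under the Alexander–Whitney diagonal and the Pontryagin product. The Eilenberg–Zilber homotopy is natural, hence equivariant, so $[\sigma_c][\sigma_{c'}]=[\sigma_{c+c'}]$. Since $3c=0$ as a cocycle,
$$([\sigma_c]-1)^3=[\sigma_{3c}]-1=0.$$

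The cocycle $\sigma_c-1$ has filtration $1$ and leading term $c$. Thus $(\sigma_c-1)^3$ has filtration $3$ and leading term $\pm\iota_*(c^3)$, and it equals $db$ for some $b$.

The filtration zero component of $b$ represents an element $v\in H^0(P;H_1(V))=V^P$. The bar $[v]$ is an invariant cycle, so it defines a cocycle of the total complex. Subtracting this cocycle and a coboundary, we may assume that $b$ has filtration $1$. Then $d_2[b]=\pm\iota_*(c^3)$.

*Step 3.* By Steps 1 and 2, $c^3\in E_2^{3,3}(L)$ is in the image of $d_2$. The automorphism $-1$ of $L$ acts on $E_2^{s,t}(L)$ by $(-1)^t$ and commutes with $d_2$. Hence $d_2=0$ on $E_2(L)$ (this is Lieberman's trick [Sa]), and $c^3=0$. ∎

### 4.2 The $E_8$ lattice

Let $P=\mathbb F_3^2$. Let $\mathbb Z^P$ have basis $e_x$ for $x\in P$, let $\epsilon$ be the sum of coordinates, and put $\mathbf 1=\sum e_x$. A standard model of the $E_8$ lattice is
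$$L=\{v\in\mathbb Z^P:3\mid\epsilon(v)\}/\mathbb Z\mathbf 1,\qquad(v,v')=\sum_xv_xv'_x-\tfrac19\epsilon(v)\epsilon(v').$$
The roots are the $72$ vectors $e_x-e_y$ and the $168$ vectors $\pm(e_x+e_y+e_z)$, with distinct indices. Translations embed $P$ in the symmetric group $\mathfrak S_9\subset W$. Put $V=L/3L$.

**Lemma 4.2.** No root vanishes identically on $V^P$.

*Proof.* The vector $3e_0\in L$ is $P$-invariant modulo $3L$. Its inner product with $e_x+e_y+e_z$ is $-1$ mod $3$.

For a nonzero linear form $\lambda$ on $P$, lift its values to $\{0,\pm1\}$ and put $v_\lambda=\sum\lambda(x)e_x$. A translation either fixes $v_\lambda$, or changes it modulo $\mathbf 1$ by $\pm3$ times the indicator vector of a line. That vector lies in $L$, so $v_\lambda$ is invariant modulo $3L$. Finally $(v_\lambda,e_x-e_y)\equiv\lambda(x-y)$, which is nonzero for suitable $\lambda$. ∎

**Lemma 4.3.** The class $c\in H^1(P;V)$ of the homogeneous cocycle $c(x,y)=e_y-e_x$ satisfies $c^3\ne0$.

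*Proof.* Let $a(x,y,z)\in\{0,\pm1\}$ lift the signed area $\det(y-x,z-x)\in\mathbb F_3$. This function is alternating and translation invariant. Regard it as an invariant alternating $3$-form on $\mathbb Z^P$.

For $y\ne z$, the area is a nonconstant affine function of $x$, so it takes each value three times. Hence the contraction $\iota_{\mathbf 1}a$ is zero over $\mathbb Z$.

The coboundary of $a$ as a homogeneous cochain is $\epsilon\wedge a$. It is divisible by $3$, because area is a cocycle. Put
$$\Phi=\tfrac13\,\epsilon\wedge a\pmod 3.$$
This is an invariant alternating $4$-form on $\mathbb F_3^P$. It satisfies $\epsilon\wedge\Phi=0$ and $\iota_{\mathbf 1}\Phi=3a=0$.

By the first identity, $\Phi$ vanishes on $\Lambda^4\ker\epsilon$. So the $3$-form $\phi=\Phi(e_x,-,-,-)$ on $\ker\epsilon\subset\mathbb F_3^P$ is independent of $x$, and is therefore $P$-invariant. By the second identity, $\phi$ descends to $\ker\epsilon/\langle\mathbf 1\rangle$. Pulling back along $V\to\ker\epsilon/\langle\mathbf 1\rangle$ gives a $P$-map $\phi\colon\Lambda^3V\to\mathbb F_3$.

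The class $\phi_*(c^3)$ is represented by
$$(w,x,y,z)\longmapsto\Phi(e_w,\,e_x-e_w,\,e_y-e_x,\,e_z-e_y)=\Phi(e_w,e_x,e_y,e_z).$$
By construction, this is the Bockstein of the area cocycle. If $s_1,s_2\in H^1(P)$ are the coordinates, area represents $s_1s_2-s_2s_1=2s_1s_2$. Hence
$$\phi_*(c^3)=2\big(\beta(s_1)s_2-s_1\beta(s_2)\big)\ne0.\qquad∎$$

### 4.3 Proof of Theorem A and of the negative part of Theorem B

Let $G=E_8$, $\ell=3$ and $k=1$. Then $A=V$, and $V\rtimes P\le E_8(q)$. Suppose there is a fundamental class. By Lemma 2.3 and restriction, some $y\in H^{248}(V\rtimes P)$ has $\operatorname{top}(y)=\Delta$.

We lower the degree using the coaction of the central subgroup $Z=V^P$, as in [BH]. Let $m\colon Z\times(V\rtimes P)\to V\rtimes P$ be multiplication. By Lemma 4.2, $\Delta|_Z$ is a nonzero polynomial. Choose a linear functional $\lambda$ on $H^{240}(Z)$ that vanishes on the ideal generated by $H^1(Z)$ and has $\lambda(\Delta|_Z)=1$. Put
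$$\omega=(\lambda\otimes1)\,m^*y\in H^8(V\rtimes P).$$

On $H^*(V)$, the map $m^*$ sends each generator $u$ to $u|_Z\otimes1+1\otimes u$. It follows that $\operatorname{top}(\omega)=\lambda(\Delta|_Z)=1$. Polynomial generators pull back to zero on $L$, so $\omega$ pulls back to a generator of $H^8(L)$.

This contradicts Proposition 4.1 and Lemma 4.3. So there is no fundamental class, and Proposition 3.2 gives Theorem A. ∎

## 5. Existence at odd primes

By [GL], it remains to treat the pairs in (1).

For an $\ell$-subgroup $Q\le W$, put $I(Q)=\operatorname{top}H^*(A\rtimes Q)$. This set is closed under multiplication by the product of any $Q$-stable finite set of characters, since such a product is the restriction of the Euler class of a monomial representation. As $|Q|$ is odd, no $Q$-orbit contains both $\alpha$ and $-\alpha$. So we may in particular multiply by $\Delta_{\Psi'}/\Delta_\Psi$ for $Q$-stable subsystems $\Psi\subset\Psi'$.

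For an integral polynomial $f$ in the characters, of the same degree as $\Delta$, define the number $\partial f$ by $\sum_W\operatorname{sgn}(w)\,wf=(\partial f)\Delta$. Lemmas 2.2 and 2.3 give the following.

**Criterion.** If $f$ is $Q$-invariant, its reduction lies in $I(Q)$, and $\partial f/|Q|$ is an $\ell$-adic unit, then $G(q)$ has a fundamental class.

Since $\partial\Delta=|W|$, it suffices in particular that $\Delta\in I(Q)$ for a Sylow subgroup $Q$.

We will use one basic class. Let $Q$ act on a lattice $M$ of rank $n<\ell$, and let $c\in H^1(M/\ell M\rtimes Q;M/\ell M)$ be the tautological class. Then
$$c^n\in H^n(M/\ell M\rtimes Q;\mathbb F_\ell)\tag{3}$$
pulls back to $\pm n!$ times a generator of $H^n(M)$, which is nonzero.

### 5.1 $E_8$ at $\ell=5$

Take $\Psi=A_4+A_4$, with standard weights $t_i$ and $t_i'$, labelled so that $t_1+t'_1+t'_2$ is a root of $E_8$. Then each $t_i+2t_i'$ is a character.

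Let $Q$, of order $5$, rotate both sets of indices simultaneously. It has no fixed vectors, so $L$ is a free module of rank two over the principal ideal domain $\mathbb Z[\zeta_5]$. The product of two classes (3) shows that $1\in I(Q)$. Hence $I(Q)$ contains
$$f=\frac{\Delta}{\Delta_\Psi}\prod_{i=1}^5(t_i+2t_i')^4.$$
When the last product is antisymmetrized over $\mathfrak S_5\times\mathfrak S_5$, a monomial survives only if its exponents in $t'$ are a permutation of $0,\dots,4$. These $5!$ monomials contribute equally. So
$$\partial f=\pm[W:W_\Psi]\cdot5!\cdot2^{10}\prod_{i=0}^4\binom4i,\qquad[W:W_\Psi]=48384.$$
This has $5$-adic valuation one, and the criterion applies.

### 5.2 $E_8$ at $\ell=3$ with $k\ge2$

A Sylow subgroup $Q$ preserves a sublattice $L'=A_2^4$ and acts on it through $C_3\wr\mathfrak S_4$. The Evens norm [Ev] of (3) gives a class in $H^8(L'/3L'\rtimes Q)$ that is nonzero on $L'$.

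We have $3L\subset L'$, so $3^kL\subset3L'$. Pull the class back to $(L'/3^kL)\rtimes Q$ and transfer it to $A\rtimes Q$. The transfer $H^8(L')\to H^8(L)$ is an isomorphism, so $1\in I(Q)$. Hence $\Delta\in I(Q)$.

### 5.3 $F_4$ at $\ell=3$

Let $Q\cong C_3^2$ be the Sylow subgroup of $W(F_4)$ lying in $W(A_2+\widetilde A_2)$, and let $\Psi$ be the long $A_2$. The next lemma gives $\Delta\in I(Q)$, and so settles $F_4$.

**Lemma 5.1.** $\Delta_\Psi\in I(Q)$.

*Proof.* The subgroup of type $A_2+\widetilde A_2$ is $(SL_3\times SL_3)/\mu_3\cong SL_3\rtimes PGL_3$, where we take the normal factor to have roots $\Psi$. Put $\Sigma=SL_3(q)$ and $\widetilde\Pi=\mathbb F_q^\times\wr C_3\le GL_3(q)$. Let $Z$ be the scalars, and put $\Pi=\widetilde\Pi/Z$. Then $A\rtimes Q\le\Sigma\rtimes\Pi$. We construct a suitable class in $H^{10}(\Sigma\rtimes\Pi)$.

By [Q2], $H^*(GL_3(q))$ has classes $c_i$ and $e_i$, of degrees $2i$ and $2i-1$. On the diagonal torus they restrict to the elementary symmetric polynomials and their differentials. Here the differential sends each polynomial generator to the corresponding exterior generator. Moreover
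$$H^*(\Sigma)=\mathbb F_3[c_2,c_3]\otimes\Lambda(e_2,e_3).$$
Indeed, the right side injects into the cohomology of the torus of $\Sigma$, and the Serre spectral sequence over $BSU(3)$ gives the matching upper bound.

Let $m\colon\Sigma\rtimes\widetilde\Pi\to GL_3(q)$ be multiplication, and write $H^*(Z)=\Lambda(x)\otimes\mathbb F_3[u]$. Restriction to the torus shows that, on $\Sigma\times Z$,
$$m^*c_2=c_2,\quad m^*e_2=e_2,\quad m^*c_3=c_3+uc_2+u^3,\quad m^*e_3=e_3+xc_2+ue_2.\tag{4}$$

Consider $\mathcal C=C^*(\Sigma)$ and $\mathcal Z=R\Gamma(Z,\mathbb F_3)$ as objects of $D(\mathbb F_3\Pi)$. Their hypercohomologies are $H^*(\Sigma\rtimes\Pi)$ and $H^*(\widetilde\Pi)$.

Over $\widetilde\Pi$, the monomials in $m^*c_2,m^*c_3,m^*e_2,m^*e_3$ split $\mathcal C$ into shifts of $\mathbb F_3$. Projection onto the summand of $m^*c_2$ is adjoint to a morphism
$$\gamma\colon\mathcal C\to\mathcal Z[-4]$$
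in $D(\mathbb F_3\Pi)$. By (4), it sends $c_2,e_3,c_3$ to $1,-x,-u$. So $\gamma$ factors through $\mathcal C'=\tau^{\ge4}\mathcal C$ and induces an isomorphism
$$\tau^{\le6}\mathcal C'\cong(\tau^{\le2}\mathcal Z)[-4].$$

Let $\nu\in H^3(\widetilde\Pi)$ be the Evens norm of a generator of $H^1(\mathbb F_q^\times)$. It restricts to $x_1x_2x_3$ on the diagonal torus, and hence to zero on $Z$. It therefore lifts to $\tau^{\le2}\mathcal Z$. So $\nu=\gamma(\xi)$ for some $\xi\in\mathbb H^7(\Pi;\tau^{\le6}\mathcal C')$.

Let $\overline{\mathcal C}$ be the summand of reduced cochains in $\mathcal C$. Its lowest cohomology class $e_2$ gives a triangle
$$\mathbb F_3[-3]\xrightarrow{\ \eta\ }\overline{\mathcal C}\longrightarrow\mathcal C'.$$
The class $\eta\in H^3(\Sigma\rtimes\Pi)$ has odd degree, so $\eta^2=0$. Hence multiplication by $\eta$, as a morphism $\overline{\mathcal C}\to\mathcal C[3]$, factors through $\mathcal C'$. Let $\omega\in H^{10}(\Sigma\rtimes\Pi)$ be the image of $\xi$ under such a factorization.

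To compute $\operatorname{top}(\omega)$, let $D\le\Pi$ be the diagonal subgroup. Split its preimage as $Z\times D$, and let $\hat e_i$ be the restriction of $m^*e_i$ to $\Sigma\rtimes D$. On $Z\times D$ we have $\nu=\delta x$, where $\delta$ is the product of a basis of $H^1(D)$. Note that $\delta$ annihilates all classes of odd degree in $H^*(D)$.

Since $\gamma(\hat e_3)\in-x+H^1(D)$, we get $\gamma(\delta\hat e_3)=-\nu$ on $Z\times D$. Over $D$, the truncation $\tau^{\le2}\mathcal Z$ is a summand of $\mathcal Z$. So $\xi|_D$ is the image of the reduced class $-\delta\hat e_3$. Also $\eta$ restricts to $\hat e_2$ modulo $H^3(D)$. Therefore
$$\omega|_{\Sigma\rtimes D}=\pm\,\delta\,\hat e_2\hat e_3.$$
Up to a unit, its top component is the Jacobian of the second and third elementary symmetric polynomials along the hyperplane of trace zero. This is the Vandermonde determinant $\pm\Delta_\Psi$. ∎

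### 5.4 $E_6$ and $E_7$ at $\ell=3$

The stabilizer in $W(E_6)$ of a subsystem $D_4$ is $W(F_4)$. It acts on the $D_4$ lattice as on the coroot lattice of $F_4$, with the roots of $D_4$ as the long roots. Keep the group $Q$ of order $9$ from §5.3.

Let $M$ be the orthogonal complement of $D_4$ in $L$. Since $D_4$ has discriminant $4$, we have $L\otimes\mathbb Z_3=(D_4\oplus M)\otimes\mathbb Z_3$. For $E_6$, the lattice $M$ has rank two, and we take its class (3). For $E_7$, it is spanned by three orthogonal roots $\gamma_1,\gamma_2,\gamma_3$ permuted cyclically by $Q$, and we take the Evens norm of a class of degree one. Multiplying by the class of Lemma 5.1 gives $\Delta_\Psi\in I(Q)$. Hence $\Delta_{D_4}\in I(Q)$ in both cases.

For $E_6$, let $\chi_1,\chi_2,\chi_3$ be the three weights of the $27$-dimensional representation orthogonal to $D_4$. They sum to zero and are permuted by $Q$. Take $f=\Delta_{D_4}(\chi_1\chi_2\chi_3)^8$. By localization,
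$$\partial f=\pm|W(D_4)|\,J=\pm192\,J,\qquad J=\int_X(\chi_1\chi_2\chi_3)^8,$$
where $X$ is the flag variety of $E_6$ with Levi type $D_4$, of complex dimension $24$.

Each $\chi_i$ is, up to sign, the pullback of the hyperplane class along a fibration of $X$ over the complex Cayley plane. That plane has dimension $16$ and degree $78$ [IM]. The fibres are $8$-dimensional quadrics, on which the other $\chi_j$ restrict to $\pm$ the hyperplane class. Thus
$$\chi_i^{17}=0,\qquad\int_X\chi_1^{16}\chi_2^8=\pm156.$$

The polynomial $F(a,b,c)=\int_X\exp(a\chi_1+b\chi_2+c\chi_3)$ is homogeneous of degree $24$ and depends only on the differences of $a,b,c$. It has degree at most $16$ in $a$, so it is divisible by $(b-c)^8$. The same holds for the other variables. Hence
$$F=\pm\frac{156}{16!\,8!}\big((a-b)(b-c)(c-a)\big)^8.$$
Taking the coefficient of $a^8b^8c^8$ gives
$$J=\pm\frac{156}{\binom{16}8}\sum_{j=0}^8(-1)^j\binom8j^3=\pm\frac{156\cdot34650}{12870}=\pm420.$$
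So $\partial f/9=\pm8960$, which is prime to $3$.

For $E_7$, take $f=(\Delta/\Delta_{E_6})\,\Delta_{D_4}(\gamma_1\gamma_2\gamma_3)^8$. Up to a common sign, $\gamma_i$ is $\chi_i$ plus a $W(E_6)$-invariant linear form. Terms involving that form have too small a degree in the other variables to survive antisymmetrization over $W(E_6)$. As $[W(E_7):W(E_6)]=56$, we get $\partial f/9=\pm56\cdot8960$. The criterion applies in both cases.

## 6. Existence at $\ell=2$

Let $Q$ be a Sylow $2$-subgroup of $W$, let $\widetilde Q$ be its preimage in the Tits group, and put $S=T\widetilde Q$.

Call a closed connected $S$-manifold $M$ of dimension $n$ *good* if $H^n_S(M)\to H^n(M)$ is onto. Let $M\to M'$ be an equivariant map. If $M$ is good, so is $M'$, by the Gysin map. If $M'$ is good and the map has odd degree, then $M$ is good.

If the manifold $K_\psi$ of (2) is good, there is a fundamental class. To see this, apply the Becker–Gottlieb transfer with fibre $K/S$, whose Euler characteristic $[W:Q]$ is odd. It therefore suffices to show that $T\subset K_\psi$ is good.

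Write $T^{(j)}$ for $T$ with the action $tn\cdot x=t^j\,nxn^{-1}$, where $j$ is even. We must treat $T^{(1-q)}$.

**Types $E_7$ and $E_8$.** There are $135$, respectively $2025$, subsystems of type $A_1^r$. So $Q$ preserves one, say $\{\pm\beta_1,\dots,\pm\beta_r\}$. The adjoint action on the corresponding real root planes gives a homomorphism $S\to O(2)\wr\mathfrak S_r$. In coordinates from a Chevalley basis, $t\in T$ acts by the rotations $\beta_i(t)$. The group $\widetilde Q$ acts by permutations combined with the maps $z\mapsto\pm z$ and $z\mapsto\pm\bar z$.

Let $O(2)$ act on a circle $C=U(1)$ as follows: the rotation $\lambda$ multiplies by $\lambda^{(1-q)/2}$, and conjugation acts as conjugation. The stabilizer of $1$ is the dihedral group $\mu_{(q-1)/2}\rtimes C_2$. Since $(q-1)/2$ is even, it has a homomorphism to $\mathbb F_2$ that is nonzero on the rotations. So $C$ is good for $O(2)$. By the Evens norm, $C^r$ is good for $O(2)\wr\mathfrak S_r$, and hence for $S$.

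The map
$$C^r\to T^{(1-q)},\qquad(z_i)\mapsto\prod_i\beta_i^\vee(z_i),$$
is $S$-equivariant, because $\prod_i\beta_i^\vee(\beta_i(t))=t^2$ and $-1\in O(2)$ acts trivially on $C$. So $T^{(1-q)}$ is good.

**Type $E_6$.** Embed $E_6$ in $E_8$ with compatible tori $T_6\subset T_8$ and compatible Sylow subgroups. Three times the orthogonal projection maps the $E_8$ lattice into the $E_6$ lattice. It induces an equivariant map $T_8^{(1-q)}\to T_6^{(3-3q)}$, so the target is good. The cubing map $T_6^{(1-q)}\to T_6^{(3-3q)}$ is equivariant and has odd degree. Hence $T_6^{(1-q)}$ is good.

This completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

Put $n=\ell^{k+2}$ and $H=SL_n/\mu_\ell$, with compact form $U$. The centre $Z$ is cyclic of order $\ell^{k+1}$. It acts by translation on $R=H^*_U(U)=H^*(\mathcal LBU)$.

*This action is faithful.* Tensor products of $\ell\times\ell$ clock and shift matrices generate an irreducible extraspecial subgroup of $SU(n)$. Its image $E\le U$ is elementary abelian and has finite centralizer. So each $z\in Z$ is a connected component of the fixed set $U^E$, and the pairs $(E,\{z\})$ are pairwise nonconjugate. By [Q1, §11], nonconjugate pairs define distinct prime ideals of $R$. The group $Z$ permutes these primes freely.

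For a graded vector space $M$, put $p(M)=\sum_i4^{-i}\dim M^i$. This is multiplicative, and finite for finitely generated algebras. Put $a=p(R)$. If $p(H^*(H(q)))\ne a$, we may take $G=H$. So assume equality, and define
$$G_j=(H^j\times\mathbb G_m)/Z,$$
with $Z$ embedded diagonally. Let $K_j$ be its compact form.

*The finite group.* By Lang's theorem, $G_j(q)$ has the normal subgroup $H(q)^j$ with quotient $\mathbb F_q^\times$. Central scalars account for the part of this quotient prime to $\ell$. So $H(q)^j\times(\mathbb F_q^\times)_{\ell'}$ is a normal subgroup of index $\ell^k$. Its permutation module has $\ell^k$ composition factors, all trivial. Shapiro's lemma gives
$$p(H^*(G_j(q)))\ge\ell^{-k}a^j.\tag{5}$$

*The loop space.* As a $U^j$-space under conjugation, $K_j$ is the mapping torus of translation by a generator of $Z$ on $U^j$. The Wang sequence and the Serre spectral sequence over $B(K_j/U^j)=BS^1$ give
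$$p(H^*(\mathcal LBK_j))\le\frac{1+1/4}{1-1/16}\;p\big((R^{\otimes j})^Z\big)=\tfrac43\,p\big((R^{\otimes j})^Z\big).\tag{6}$$

*Comparison.* We use the standard fact that high tensor powers of a faithful module are mostly free. Choose a homogeneous $v\in R$ not fixed by the subgroup of order $\ell$ in $Z$. Its translates are pairwise nonproportional, since $Z$ acts unipotently. For $h=|Z|$, their $h$-th tensor powers are therefore linearly independent. They span a free $\mathbb F_\ell Z$-submodule of $R^{\otimes h}$, which is a direct summand.

Let $R'$ be a graded complement, so that $p(R')<a^h$. Then $R^{\otimes hi}$ is the sum of a free module and $R'^{\otimes i}$. Hence, as $j\to\infty$ through multiples of $h$,
$$p\big((R^{\otimes j})^Z\big)\le\big(\ell^{-k-1}+o(1)\big)a^j.$$
Since $4/3<\ell$, the bound (6) is eventually smaller than the bound (5). So some Betti number of $G_j(q)$ exceeds the corresponding Betti number of $\mathcal LBK_j$. ∎

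## References

* [AP] C. Allday, V. Puppe, *Cohomological Methods in Transformation Groups*, Cambridge, 1993.
* [BH] C. Broto, H.-W. Henn, Some remarks on central elementary abelian $p$-subgroups and cohomology of classifying spaces, *Quart. J. Math.* 44 (1993).
* [BM] G. Brumfiel, I. Madsen, Evaluation of the transfer and the universal surgery classes, *Invent. Math.* 32 (1976).
* [BS] A. Borel, J.-P. Serre, Sur certains sous-groupes des groupes de Lie compacts, *Comment. Math. Helv.* 27 (1953).
* [Ev] L. Evens, *The Cohomology of Groups*, Oxford, 1991.
* [FM] E. Friedlander, G. Mislin, Cohomology of classifying spaces of complex Lie groups and related discrete groups, *Comment. Math. Helv.* 59 (1984).
* [Fr] E. Friedlander, *Étale Homotopy of Simplicial Schemes*, Princeton, 1982.
* [GL] J. Grodal, A. Lahtinen, String topology of finite groups of Lie type, arXiv:2003.07852.
* [IM] A. Iliev, L. Manivel, The Chow ring of the Cayley plane, *Compos. Math.* 141 (2005).
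* [Ka1] M. Kameko, Finite Chevalley groups and loop groups, arXiv:0810.1678.
* [Ka2] M. Kameko, Cohomology of classifying spaces of loop groups and finite Chevalley groups associated with spin groups, arXiv:1402.4594.
* [KK] D. Kishimoto, A. Kono, On the cohomology of free and twisted loop spaces, *J. Pure Appl. Algebra* 214 (2010).
* [LS] R. Levi, N. Seeliger, Loop space homology associated to the mod 2 Dickson invariants, arXiv preprint, 2010.
* [Pe] A. Petrov, Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator, arXiv:2302.11389.
* [Q1] D. Quillen, The spectrum of an equivariant cohomology ring I, II, *Ann. of Math.* 94 (1971).
* [Q2] D. Quillen, On the cohomology and $K$-theory of the general linear groups over a finite field, *Ann. of Math.* 96 (1972).
* [Sa] C.-H. Sah, Cohomology of split group extensions, *J. Algebra* 29 (1974).
* [Te] M. Tezuka, On the cohomology of finite Chevalley groups and free loop spaces of classifying spaces, *RIMS Kôkyûroku* 1057 (1998).
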